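\documentclass[11pt,oneside,leqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem*{THM}{Main Result}
\newtheorem*{COR}{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title[Heights on general hypersurfaces]{Heights of Algebraic Points on General Hypersurfaces in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Jet differentials. Function fields. Inseparable points. Lang--Vojta conjecture.}

\begin{document}
\begin{abstract}
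We prove a height inequality of Lang--Vojta type for general hypersurfaces of degree $d\ge Cn(\log n)^{3/2}$ in $\PP^n$ over function fields of characteristic $p$. It holds for all algebraic points, separable or not, with no exceptional set. It follows that almost every such hypersurface over a global function field has finitely many points over every finite extension. The degree bound is optimal up to the logarithmic factor.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Bbbk$ be an algebraically closed field of characteristic $p>0$, let $K$ be the function field of a smooth projective curve $B_0$ over $\Bbbk$, and let $X\subset\PP^n_K$, $n\ge3$, be defined by a form $F$ of degree $d$. A point $x\in X(\bar K)$ is a map $x\colon B\to\PP^n$ from the smooth model $B$ of $K(x)$. Put:
\[
h(x):=\frac{\deg x^*\cO(1)}{[K(x):K]},\qquad g(x):=\frac{g(B)}{[K(x):K]}.
\]
The arithmetic counterpart of the hyperbolicity of general hypersurfaces, in the spirit of Lang and Vojta, is that $h(x)$ should be bounded linearly in $g(x)$. In characteristic $p$ this needs a hypothesis on the way $X$ varies: a constant hypersurface contains all the Frobenius iterates of each of its points.

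For curves, such inequalities in characteristic $p$ are known from work of Szpiro and of Kim (see \cite{Kim}). In higher dimension, rational points in characteristic $p$ have been studied on subvarieties of abelian varieties \cite{Hru} and on varieties with ample cotangent bundle \cite{GR}. Hypersurfaces of dimension at least two belong to neither class, and one has to use jets of higher order.

One approach to jets is to compute a Morse intersection number on the Demailly tower \cite{DMR}. In \cite{Dar}, Darondeau gives a residue formula for this number and asks whether the resulting degree bound, of order $n^n$, can be made exponential. Over $\mathbb C$, B\'erczi and Kirwan \cite{BK} have since proved hyperbolicity in degree $O(n^4)$; see also \cite{Cad24}. By an analytic method, Guo, Hou and Xie \cite{GHX} reach the sharp degree $2n-2$ for almost every complex hypersurface when $n$ is large.

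In \cite{Mou}, which is the closest antecedent of our statement, Mourougane uses jets to show that the sections of a generic, sufficiently moving family of complex hypersurfaces of large degree lie in a proper closed subset.

In characteristic $p$, Cadorel \cite{Cad26} constructs jet differentials on varieties of general type. Riedl and Woolf \cite{RW} exclude rational curves from very general hypersurfaces of degree at least $2n-1$. They point out that the positivity arguments of Ein and Voisin do not readily survive inseparable base change.

Inseparability is also the main difficulty here. When one differentiates along a point $x$ such that $K(x)/K$ has inseparable degree $q$, the equation $F$ only starts to move at order $q$, and $q$ is unbounded.

\medskip
We can now state our result. Write $S=\Bbbk[x_0,\dots,x_n]$. Fix a separating element $t\in K$, and let $D^{(j)}$ be the Hasse derivatives with respect to $t$, acting on the coefficients of forms.

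\begin{THM}
There is an absolute constant $C$ with the following property. Suppose that:
\[
d\ge C\,n(\log n)^{3/2}.
\]
Then there are an integer $\kappa\le Cn$, a constant $M$ and a nonzero polynomial $\Delta$ on $S_d^{\kappa+1}$, depending only on $n$, $d$ and $\Bbbk$, such that if:
\[
\Delta\bigl(F,D^{(1)}F,\dots,D^{(\kappa)}F\bigr)\ne0,
\]
then every point $x\in X(\bar K)$, separable or not, satisfies:
\[
h(x)\le M\,g(x)+O(1).
\]
The term $O(1)$ depends on $K$, $t$ and $F$, but not on $x$.
\end{THM}

\begin{COR}
Let $K$ be a global function field and $d\ge Cn(\log n)^{3/2}$. Consider the forms of degree $d$ whose coefficients have poles bounded by an effective divisor $E$ of $K$. As $\deg E\to\infty$, all but an exponentially small proportion of them define a hypersurface $X$ such that $X(L)$ is finite for every finite extension $L$ of $K$.
\end{COR}

The proof follows Siu's strategy \cite{Siu} of differentiating a jet differential across the universal family. It has three steps.
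\begin{description}
\item[\scshape Step 1] Construct a jet differential of order $O(n)$ on hypersurfaces of $\PP^{2n+1}$, with a large negative twist and with small multiplicity at every jet over a general point. We refine Demailly's probabilistic use of the Morse inequalities \cite{Dem11} by estimates for Gaussian matrices.
\item[\scshape Step 2] Realize $X$ as a linear section of such a hypersurface, so that $x$ becomes a general point. This is the technique of Riedl and Yang \cite{RY}.
\item[\scshape Step 3] Bound the slopes of the normal bundle of the jet of $x$ in the universal jet space. The slanted vector fields of \cite{Dar16} have poles of order proportional to $\kappa$, which is too much here. The new point is that the extra coordinates of Step 2 absorb most of this negativity.
\end{description}

\subsection*{Limits of the result}
For $d\le2n-3$ every hypersurface contains a line, so both statements fail. We do not know how to remove the factor $(\log n)^{3/2}$. The constant $M$ and the polynomial $\Delta$ are not explicit. The Main Result bounds the height on the perfect closure of each finite extension of $K$, but we do not prove finiteness there.

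\section{Jet differentials on moving hypersurfaces}

\subsection*{The twisted jet space}
Fix integers $\kappa$, $k:=\kappa+1$ and $1\le q\le k$. Let $R_q\subset\Bbbk[\tau]/(\tau^k)$ be the subalgebra generated by $\tau^q$. Let $\mathbb S^N$ be the affine space of forms $\Phi=\sum\Phi_j\tau^{qj}$ of degree $d$ in $x_0,\dots,x_N$ with coefficients in $R_q$. Put $\nu:=N-1$ and:
\begin{align*}
\mathcal Y&:=\{(\Phi,y)\in\mathbb S^N\times\PP^N:\ \Phi_0(y)=0,\ d\Phi_0(y)\ne0\},\\
\mathcal J&:=\{(\Phi,\gamma):\ \gamma\in\PP^N(\Bbbk[\tau]/(\tau^k)),\ \Phi(\gamma)=0,\ (\Phi,\gamma(0))\in\mathcal Y\}.
\end{align*}
Both are smooth. The group $GL_{N+1}(R_q)$ acts on them, and so does $\mathbb G_m$, by $(\Phi(\tau),\gamma(\tau))\mapsto(c\,\Phi(c\tau),\gamma(c\tau))$. We also write $\cO(1)$ for its pullback by $\gamma(0)$.

The map $\mathcal J\to\mathcal Y$ has affine spaces as fibers. Choose $\nu$ local functions on $\PP^N$ that are \'etale coordinates on $Y=\{\Phi_0=0\}$. Their coefficients of $\tau^j$ along $\gamma$ form a vector $y_j$, and $y_1,\dots,y_\kappa$ are coordinates on the fiber. A change of coordinates acts on $y_j$ by the Jacobian matrix, and adds a polynomial in $y_1,\dots,y_{j-1}$ of weighted degree at most $j$.

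For $l\in\mathbb N^\kappa$, put $|l|=\sum l_j$ and $\|l\|=\sum jl_j$. The polynomials of weighted degree at most $m$ form a vector bundle $E_m$ on $\mathcal Y$. Order the multidegrees by comparing $l_\kappa$ first, then $l_{\kappa-1}$, and so on. This filters $E_m$ with graded pieces:
\[
S^l\Omega:=\Sym^{l_1}\Omega_Y\otimes\dots\otimes\Sym^{l_\kappa}\Omega_Y\qquad(\|l\|\le m).
\]
A translation of the fiber does not change the leading term of a polynomial. Hence \emph{a nonzero polynomial of leading multidegree $l$ vanishes to order at most $|l|$ at every point of the fiber.}

\subsection*{Existence of jet differentials}
We use the holomorphic Morse inequality \cite{Dem85}. For a Hermitian line bundle $L$ with Chern form $\Theta$ on a compact complex manifold of dimension $D$, it states that $(h^0-h^1)(L^T)\ge\frac{T^D}{D!}\int\Theta^D-o(T^D)$, where the integral is over the set on which $\Theta$ has at most one negative eigenvalue.

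\begin{Prop}\label{exist}
There are absolute constants $C_0,C_1$ such that, for $\nu\ge2$, $\kappa=C_0\nu$ and $d\ge C_1\nu\log\nu$, there are integers $m,a\ge1$ and a nonzero $P\in H^0(\mathcal Y,E_m(-a))$ whose leading multidegree satisfies:
\[
|l|\le C_1\,a\,\frac{\nu\log\nu}{d}.
\]
\end{Prop}

\begin{proof}
It suffices to find $P$ on the generic fiber $Y$ of $\mathcal Y\to\mathbb S^N$ and to clear denominators. Put $a_0=(d-1)/16$ and $\lambda=40\nu\log\kappa$. Once $C_0$ is fixed, take $C_1$ so large that $a_0\ge4\lambda$. For large $T$, put $a=\lfloor Ta_0\rfloor$ and call $l$ \emph{large} if $|l|>T\lambda$. We look for a section whose leading multidegree is not large.

Let $\mathbf P$ be the fiber product of $\kappa$ copies of the bundle of lines of $T_Y$, and let $D$ be its dimension. Let $H$ be the hyperplane class, and let $\xi_l$ be the line bundle with direct image $S^l\Omega$. The same objects exist for the generic $\Phi$ in characteristic zero. Semicontinuity and the exact sequences of the filtration give:
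\[
h^0(Y,E_m(-a))\ge\sum_{\|l\|\le m}(h^0-h^1)(\mathbf P_{\mathbb C},\xi_l-aH).
\]
Since $\Omega_Y(2)$ is globally generated, $\xi_l+2|l|H$ is nef. By Fujita's vanishing theorem there is a fixed very ample $A_0$ with $h^0(Y,S^l\Omega(-a))\le\chi(\xi_l+2|l|H+A_0)$ for all $l$. Suppose that for every $m$ all the leading multidegrees are large. Multiplying by $e^{-m/T}$ and summing over $m$, we get:
\begin{equation}\label{sum}
\sum_l e^{-\|l\|/T}\Bigl((h^0-h^1)(\mathbf P_{\mathbb C},\xi_l-aH)-\mathbf 1_{\rm large}\,\chi(\xi_l+2|l|H+A_0)\Bigr)\le0.
\end{equation}

Give $Y_{\mathbb C}$ the Fubini--Study metric $\omega$, with second fundamental form $I\!I$. By the Gauss equation, at a tuple of unit vectors $(v_j)$ the horizontal part of the curvature of $\xi_l$ is $W-W'$, where:
\[
W(w)=\sum l_j|I\!I(v_j,w)|^2,\qquad W'(w)=\sum l_j\bigl(|w|^2+|\langle v_j,w\rangle|^2\bigr).
\]
The vertical part is positive and there is no mixed part. The form $\varpi(w)=\|I\!I(\cdot,w)\|^2$ represents $K_Y+(\nu+2)H=(d-1)H$. So $-a_0H$ is represented by $-\varpi/8+a_0\omega$. Put:
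\[
\Theta=W-W'-\tfrac18\varpi+a_0\omega,\quad
\Theta'=W-W'+2|l|\omega,\quad
\Psi=W+\varpi+(a_0+|l|)\omega.
\]
Then $-2\Psi\le\Theta\le2\Psi$ and $0\le\Theta'\le\Psi$.

Divide \eqref{sum} by $T^{D+\kappa}$ and let $T\to\infty$, with $l/T$ as the variable of a Riemann sum. The Morse inequality applies along sequences converging to a real class. Indeed, adding a fixed very ample divisor changes each $h^i$ by $O(T^{D-1})$, as one sees by restricting to it. The terms are bounded by $O((T+|l|)^D)$, so Fatou's lemma applies.

The limiting measure is proportional to $\prod l_j^{\nu-1}e^{-jl_j}\,dl_j\,dv_j$. This is the law for which the $g_j=\sqrt{jl_j}\,v_j$ are independent standard complex Gaussian vectors. We obtain:
\begin{equation}\label{gauss}
\int_Y\mathbb E\bigl[\mathbf 1_{\mathrm{index}\,\Theta\le1}\det\Theta-\mathbf 1_{|l|>\lambda}\det\Theta'\bigr]\,\omega^\nu\le0 .
\end{equation}

At a point of $Y$, let $\mathcal G$ be the event that $|l|\le\lambda$ and that $\sum|\langle g_j,u\rangle|^2\ge\kappa|u|^2/4$ for all $u$. On $\mathcal G$ we have $W\ge\varpi/4$, hence $\Theta\ge\frac12(W+a_0\omega)\ge\Psi/10$. The quantity in brackets in \eqref{gauss} is therefore at least:
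\[
\bigl(10^{-\nu}-3\cdot2^\nu\,\mathbf 1_{\mathcal G^c}\bigr)\det\Psi .
\]
We have $\mathbb E\,e^{|l|/2}=\prod(1-\frac1{2j})^{-\nu}\le(2\kappa)^\nu$. For $\kappa/\nu$ large, the least singular value of a $\kappa\times\nu$ Gaussian matrix is less than $\sqrt\kappa/2$ with probability at most $2e^{-c\kappa}$, where $c>0$ is absolute \cite{Ver}. So $\mathcal G^c$ has probability at most $e^{-14\nu}$ if $C_0$ is large.

Finally, $f=\det\Psi$ is a positive polynomial of degree at most $2\nu$ in Gaussian variables. Hypercontractivity \cite{Jan} gives $\|f\|_4\le3^\nu\|f\|_2$, so $\|f\|_2\le9^\nu\|f\|_1$ by H\"older's inequality. By Cauchy--Schwarz, the expectation in \eqref{gauss} is at least $(10^{-\nu}-3\cdot18^\nu e^{-7\nu})\,\mathbb Ef>0$. This is a contradiction.
\end{proof}

\subsection*{Passing to linear sections}
From now on $N=2n+1$, and $\kappa,a,l$ are as in Proposition \ref{exist}. An \emph{extension} of $\Phi\in\mathbb S^n$ is a form in $\mathbb S^N$ that restricts to $\Phi$.

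\begin{Prop}\label{base}
There are a dense open set $U\subset\mathbb S^n$ and a finite set $\mathcal P$ of $\mathbb G_m$-homogeneous sections of $\cO(-a)$ on $\mathcal J$ with the following property, over any algebraically closed extension of $\Bbbk$. Let $\Phi\in U$ and $\Phi_0(x)=0$. For a general extension $\Phi'$, the pair $(\Phi',x)$ lies in $\mathcal Y$, and at every point of $\mathcal J$ above it some member of $\mathcal P$ vanishes to order at most $|l|$.
\end{Prop}

\begin{proof}
Call a point of $\mathcal Y$ \emph{good} if some translate of it under $GL_{N+1}(R_q)$ lies outside the zero set of the leading term of $P$. The good points form a dense open set, and finitely many translates of $P$ suffice for all of them. Let $\mathcal P$ consist of the homogeneous components of these translates. We must show that $(\Phi',x)$ is good.

We adapt the argument of \cite{RY}. Let $o=(1:0:\dots:0)$, and let $V_j\subset\mathbb S^j$ be defined by $\Phi_0(o)=0$. Let $Z_j\subset V_j$ consist of the forms with no extension $\Phi'$ such that $(\Phi',o)$ is good. This is a proper closed subset. It is invariant under the connected group $G_j$ of those $g\in GL_{j+1}(R_q)$ with $g(0)o=o$. The preimage of $Z_j$ in $V_{j+1}$ lies in $Z_{j+1}$.

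Suppose that $Z_j$ is nonempty and has the same codimension as $Z_{j+1}$. Then the preimage $Z'$ of a largest component of $Z_j$ is a component of $Z_{j+1}$, so it is $G_{j+1}$-invariant. It is stable under adding any multiple of $x_{j+1}$, hence under adding any element of the span of the $G_{j+1}$-translates of these multiples. The translates of $x_{j+1}$ include all nonzero linear forms vanishing at $o$, and also $x_{j+1}+\tau^qx_0$. So this span is $V_{j+1}$, and $Z'=V_{j+1}$, which is absurd.

Thus $Z_n$ is empty or has codimension at least $n+2$. The pairs $(\Phi,x)$ with no good extension then form a set of dimension less than $\dim\mathbb S^n$. Let $U$ be the complement of the closure of its projection.
\end{proof}

\section{Slopes along a family of jets}

\subsection*{Curves of small degree}
We begin with two lemmas over an algebraically closed field. An integral curve $\Gamma\subset\PP^n$ of degree $r$ has arithmetic genus $p_a\le r^2/2$, and its ideal sheaf is $r$-regular \cite{GLP}. In particular this ideal sheaf is generated by forms of degree $r$. For $j\ge r$, the forms of degree $j$ map onto $O_j:=H^0(\Gamma,\cO(j))$, which has dimension $jr+1-p_a$.

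Given finitely many smooth points of $\Gamma$, a general projection to $\PP^2$ is birational on $\Gamma$ and is an isomorphism over their images. It suffices that the center miss the cones over $\Gamma$ with these vertices, so this holds in any characteristic.

\begin{Lem}\label{transv}
Let $k\ge n$ and $d>14k$. There is a dense open set of forms $F\in S_d$ with the following property, over any algebraically closed extension of $\Bbbk$:
\begin{itemize}
\item[(T)] on each integral curve of degree $r\le3k$, the form $F$ is not identically zero and vanishes at no fewer than $(d-14k)r$ distinct smooth points.
\end{itemize}
\end{Lem}

\begin{proof}
A curve is determined by a birational plane projection and by $n-2$ sections of a line bundle of degree $r$ on its normalization. So these curves depend on at most $r(r+3)/2+(n-2)(r+1)\le2r^2+2nr$ parameters.

On a fixed curve, the sections of $\cO(d)$ that are zero, or that have at most $u$ distinct zeros on the normalization, depend on at most $u+1$ parameters. The corresponding forms have codimension at least $dr-r^2/2-u$. So a general $F$ has at least $dr-3r^2-2nr$ distinct zeros on every normalization. At most $r^2$ of them lie over singular points.
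\end{proof}

\begin{Lem}\label{onto}
Let $\Gamma$ be integral of degree $r$, with $\beta\ge r$ and $\alpha\ge\beta+r$. Let $V\subset O_{\alpha+\beta}$ be a subspace of dimension greater than $(\alpha+r)r$. For a general form $A$ of degree $\alpha$, the space $V$ maps onto $H^0(\cO_{\Gamma\cap A}(\alpha+\beta))$.
\end{Lem}

\begin{proof}
By Riemann--Roch, any $j\le\beta r$ distinct smooth points impose independent conditions on $O_\alpha$. The pairs consisting of $A$ and $j$ such points of $\Gamma\cap A$ thus form an irreducible variety of the same dimension as the space of forms $A$. General points impose independent conditions on $V$. Hence, for general $A$, so do any $j\le\beta r$ points of the reduced scheme $\Gamma\cap A$.

Let $V'$ be the kernel of multiplication by $A$ from $O_\beta$ to $O_{\alpha+\beta}/V$. Then $\dim V'>r^2$. In a linear space of maps, every member sends the kernel of a member of maximal rank into its image. So $O_\alpha V'\subset V+AO_\beta$.

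Let $\lambda$ be a functional on $H^0(\cO_{\Gamma\cap A}(\alpha+\beta))$ that kills $V$. For $v\in V'$, the functional $v\lambda$ kills the image of $O_\alpha$ in $H^0(\cO_{\Gamma\cap A}(\alpha))$, which has codimension $p_a<\dim V'$. So $v\lambda=0$ for some $v\ne0$. Then $\lambda$ is supported on at most $\beta r$ points, and therefore $\lambda=0$.
\end{proof}

\subsection*{Conventions on slopes}
Let $x\colon B\to\PP^n$ be a nonconstant map from a smooth projective curve, and put $L=\Bbbk(B)$. In this section \emph{all degrees on $B$ are divided by $\deg x^*\cO(1)$}. They do not change when $B$ is replaced by a finite cover, which we do freely.

For a vector bundle $\mathcal E$, we write $\mathcal E\ge-\mu$ if every quotient line bundle of $\mathcal E$, on every finite cover, has degree at least $-\mu$. In other words, the twist of $\mathcal E$ by $\mu$ is nef. This property passes to extensions and to targets of generically surjective maps. We use two further facts.

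First, after a Frobenius cover, $\mathcal E$ has a subbundle $\mathcal E^{\ge-\mu}\ge-\mu$ such that all nonzero subsheaves of the quotient, on all covers, have slope less than $-\mu$ \cite[Theorem 2.7]{Lan}.

Second, if $\mathcal E\ge-\mu$, then line subsheaves of $\Sym^j\mathcal E^\vee$ have degree at most $j\mu$. Indeed, on a high Frobenius cover the genus is negligible, so $\mathcal E$ becomes globally generated after a twist of degree close to $\mu$.

\subsection*{Curves over $L$}
Let $\Gamma\subset\PP^n_L$ be a geometrically integral curve of degree $r$, with closure $\bar\Gamma\subset\PP^n\times B$. Its \emph{height} is $\eta=H^2\cdot\bar\Gamma$, with the same normalization. A general hyperplane defined over $\Bbbk$ contains no component of a fiber of $\bar\Gamma\to B$. After a cover it cuts $\bar\Gamma$ in $r$ sections, whose heights add up to $\eta$.

A general projection defined over $\Bbbk$ maps $\bar\Gamma$ finitely and birationally onto a surface $\{\Pi=0\}\subset\PP^2\times B$. Here $\Pi$ is a form of degree $r$ with coefficients in a line bundle $\mathcal H$ of degree $\eta$. We call such a $\Pi$ a \emph{cone} of $\Gamma$. The cones have no common zero outside $\Gamma$, and they generate its ideal at every smooth point.

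\subsection*{The slope estimate}
Let $Z$ be an effective divisor on $B$. For $1\le k'\le k$, consider the sheaf of algebras:
\[
\cA_{k'}=\bigoplus_{i<k'}\cO(iZ)\,\tau^i\qquad(\tau^{k'}=0).
\]
Let $\gamma\colon\Spec\cA_{k'}\to\PP^n$ extend $x$, and let $\cA_{k'}(j)$ be the direct image of $\gamma^*\cO(j)$ on $B$. It is filtered by line bundles of degrees $j+i\deg Z$.

\begin{Prop}\label{slope}
Let $k\ge n$, $\mu\ge1$ and $e$ be integers with:
\[
100k\le e\le d/4,\qquad \mu e^2\ge1000\,kd.
\]
Suppose that $\deg Z\le1/k$, that $\gamma$ is a closed immersion at the generic point of $B$, and that $F(\gamma)=0$ for some $F\in S_d\otimes H^0(\cO(Z))$ whose generic value satisfies \textup{(T)}. Then for a general $A\in S_{d-e}$ the map:
\[
(S_d\otimes\cO_B)\oplus\cA_{k'}(e)\longrightarrow\cA_{k'}(d),\qquad(G,v)\longmapsto G(\gamma)+Av,
\]
is surjective, and its kernel $\cK'$ satisfies $\cK'\ge-(2\mu+4)$.
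\end{Prop}

We prepare the proof with two lemmas, under the same hypotheses. Put $\alpha=d-e$ and $\theta=32k/e\le1$. Let $\xi\subset\PP^n\times B$ be the scheme-theoretic image of $\gamma$, which is flat of degree $k'$ over $B$. Let $M_j\subset S_j\otimes\cO_B$ be the subbundle of forms vanishing on $\xi$. For $j\ge k$, forms of degree $j$ restrict surjectively to every fiber of $\xi$.

The first lemma confines the negativity of $M_d$ to a curve of small degree and height. It uses the following cases of the theorems of Macaulay, Gotzmann and Green \cite[\S\S4.2--4.3]{BH}, for a standard graded algebra $R$ over an infinite field.
\begin{itemize}
\item If $\dim R_j\le j$, then $\dim R_{j+1}\le\dim R_j$. If equality holds and the ideal of $R$ is generated in degrees at most $j$, then $\dim R_i$ is constant for $i\ge j$.
\item If $\dim R_j\le2kj$ and $j>9k$, then $\dim(R/\ell R)_j\le3k$ for a general linear form $\ell$. Indeed, the Macaulay expansion of $\dim R_j$ consists of terms $\binom ii$ and of at most $3k$ terms $\binom{i+1}i$.
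\end{itemize}

\begin{Lem}\label{curve}
After a cover of $B$, there are a homogeneous ideal $J\subset S\otimes L$ and a subscheme $\Gamma\subset\PP^n_L$, empty or of pure dimension one, with the following properties.
\begin{enumerate}
\item $J_d$ is the generic fiber of the image of a map from a bundle $\ge-1$ to $M_d$.
\item For general $A\in S_\alpha$, restriction gives an isomorphism:
\[
\bigl((S\otimes L)/(J,A)\bigr)_d\simeq H^0(\cO_{\Gamma\cap A}(d)).
\]
\item The reduced components $\Gamma_i$ of $\Gamma$ are geometrically integral. Their multiplicities $m_i$, degrees $r_i$ and heights $\eta_i$ satisfy $\sum m_ir_i\le3k$ and $\sum m_i\eta_i\le\theta$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $b=\lfloor e/3\rfloor$. For $j\le2b$, let $N_j=M_j^{\ge-1}$ and $\cR_j=(S_j\otimes\cO_B)/N_j$. We have $S_1N_j\subset N_{j+1}$, so $\cR$ is a graded algebra up to degree $2b$.

The bundle $\cR_j$ is globally generated. It is an extension of a subsheaf of $\cA_{k'}(j)$ by $Q_j=M_j/N_j$, whose slopes are less than $-1$. Therefore:
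\[
0\le\deg\cR_j\le k(j+1)-\rk Q_j .
\]
In particular $\rk\cR_b\le2kb$.

Let $\ell\in S_1$ be general, and put $\bar\cR_j=\cR_j/\ell\cR_{j-1}$. For $j\ge b$, the ranks of these sheaves are at most $3k$ and do not increase. The kernel of $\ell$ on $\cR_{j-1}$ lies in $Q_{j-1}$, so it has degree at most zero. Thus:
\[
0\le\deg\bar\cR_j\le\deg\cR_j-\deg\cR_{j-1}.
\]
Among the $j\in[b,2b)$, fewer than $b/4$ have $\deg\bar\cR_j>8k$, and at most $3k$ have $\rk\bar\cR_{j+1}<\rk\bar\cR_j$. Choose $j_0$ in this interval with neither property, and put $\rho=\rk\bar\cR_{j_0}$.

Let $J$ be generated by the generic fiber of $N_{j_0}$. This gives (1). By Gotzmann's theorem, $(S\otimes L)/(J,\ell)$ has dimension $\rho$ in every degree $j\ge j_0$. So $J$ defines a scheme of dimension at most one. Let $\Gamma$ be its purely one-dimensional part. We may assume that $\ell$ was chosen general for each of the finitely many possible ideals $J$. Then $\deg\Gamma=\rho\le3k$, and in degrees $j\ge j_0$ the quotient by $(J,\ell)$ is $H^0(\cO_{\Gamma\cap\ell}(j))$.

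Filtering by powers of $\ell$ shows that for $A=\ell^\alpha$ the map in (2) is surjective, with source of dimension at most $\alpha\rho$. Both conditions are open in $A$, and the target has dimension $\alpha\rho$. This proves (2).

Let $\Gamma'$ be the closure of $\Gamma\cap\ell$ in $\PP^n\times B$. For $j\ge\rho$, the direct image of $\cO_{\Gamma'}(j)$ is globally generated, and its degree increases by $\sum m_i\eta_i$ with each step in $j$. For $j=j_0$ it is $\bar\cR_{j_0}$ modulo torsion. Hence $(j_0-\rho)\sum m_i\eta_i\le8k$. Since $j_0-\rho\ge e/4$, this proves (3).
\end{proof}

The second lemma uses $F$ to produce many forms of small height on each component. The idea is to remove one zero of $F$ at a time.

\begin{Lem}\label{many}
Let $\Gamma_0\subset\PP^n_L$ be geometrically integral, of degree $r\le3k$ and height $\eta\le\theta$. Let $0\le c\le3k$ be an integer with $c\eta\le r\theta$. After a cover of $B$, the image of $S_{d-c}\otimes\cO_B$ in $H^0(\Gamma_0,\cO(d-c))$ contains a locally free subsheaf $\cU$ such that:
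\[
\cU\ge-(2\mu+3),\qquad\rk\cU>(\alpha+r)r,
\]
and such that the generic fiber of $\cU$ lies in the image of $M_{d-c}\otimes L$.
\end{Lem}

\begin{proof}
By (T), after a cover, $F$ vanishes at no fewer than $(d-14k)r$ distinct smooth $L$-points $w$ of $\Gamma_0$. Their heights $h_w=\deg w^*\cO(1)$ add up to at most $d\eta+r\deg Z$. Discard $x$, if it is among them, and those with $rh_w>\mu$. At least $(d-18k-d\theta/\mu)r$ points remain.

Choose general coordinates, so that the projection $(x_0:x_1:x_2)$ is an isomorphism over the images of the remaining points. Let $\Pi$ be the corresponding cone, and let $\Sigma$ be the normalization of $\bar\Gamma_0$. It is also the normalization of $\{\Pi=0\}$.

For a remaining point $w$, put $u_i=w_0x_i-w_ix_0$ for $i=1,2$. Expanding $\Pi(w_0x_0,w_1x_0+u_1,w_2x_0+u_2)$ gives:
\[
w_0^r\,\Pi(x)=u_1\Pi'+u_2\Pi'',
\]
where $\Pi'$ and $\Pi''$ are linear in the coefficients of $\Pi$ and have degree $r-1$ in each of $x$ and $w$. On $\Sigma$, put $\psi_w=\Pi''/u_1=-\Pi'/u_2$.

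The only curve of $\Sigma$ on which $u_1=u_2=0$ is the section $w$, because no fiber has a component in $x_0=0$. The plane curve is smooth at $w$, so $\Pi'$ and $\Pi''$ do not both vanish there. Hence $\psi_w$ has a simple pole along $w$ and no other pole.

The sections $x_0^2F\psi_w$ are therefore regular and linearly independent. They take values in $\cO(d+r)$, twisted by line bundles on $B$ of degrees $\eta+(r-2)h_w+\deg Z\le\mu+2$. They define an injection:
\[
\cU_1\hookrightarrow\pi_*\cO_\Sigma(d+r),\qquad\cU_1\ge-(\mu+2),
\]
where $\pi\colon\Sigma\to B$ and $\cU_1$ is a sum of line bundles indexed by the points $w$.

We now lower the degree. Let $\ell\in S_1$ be general, and put $b=c+2r$. Then $b\le9k$ and $b\eta\le3r\theta$. Let $\cU_2\subset\cU_1$ consist of the sections divisible by $\ell^b$ on $\Sigma$, and put $\mathcal C=\cU_1/\cU_2$.

The divisor $\Sigma_\ell$ of $\ell$ is reduced, and we may assume that it is a union of $r$ sections. The sheaf $\mathcal C$ is filtered by subsheaves of $b$ bundles $\pi_*\cO_{\Sigma_\ell}(j)$ with $0\le j\le2d$. Each of these bundles embeds in a sum of $r$ line bundles of nonnegative degrees with total $j\eta$. Hence:
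\[
\rk\mathcal C\le9kr,\qquad\deg\mathcal C\le6rd\theta.
\]
Let $\cU_3=\cU_2^{\ge-2\mu-2}$, and let $u$ be its corank in $\cU_2$. Then:
\[
-(\mu+2)(u+\rk\mathcal C)\le\deg(\cU_1/\cU_3)\le-(2\mu+2)u+\deg\mathcal C.
\]
So $u\le27kr+6rd\theta/\mu$, and the numerical hypotheses give:
\[
\rk\cU_3\ge(d-54k-7d\theta/\mu)\,r\ge(d-0.77\,e)\,r>(\alpha+r)r.
\]

Let $\partial\Pi$ be a nonzero partial derivative of $\Pi$. Partial derivatives of the equation of a reduced hypersurface lie in the conductor of its normalization. So multiplication by $x_0\,\partial\Pi/\ell^b$ maps $\cU:=\cU_3\otimes\mathcal H^{-1}$ into the direct image of $\cO(d-c)$ on $\{\Pi=0\}$. This direct image consists of restrictions of forms. Clearly $\cU\ge-(2\mu+3)$.

If $x\in\Gamma_0$, an element of the generic fiber of $\cU$ is $F$ times an element of the local ring $\cO_{\Gamma_0,x}$, again because $\partial\Pi$ lies in the conductor. So in all cases it vanishes on the scheme $\xi_L\cap\Gamma_0$. The ideal sheaf of $\Gamma_0$ is generated in degree $r$, and $d-c\ge r+k$. We can therefore correct a form representing this element by a form vanishing on $\Gamma_0$, so that it vanishes on $\xi_L$.
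\end{proof}

\begin{proof}[Proof of Proposition \ref{slope}]
The first summand maps onto $\cA_{k'}(d)$ outside a finite subset of $B$, and the second does so wherever $A(x)\ne0$. This gives surjectivity for general $A$.

Take $J$ and $\Gamma$ from Lemma \ref{curve}. Construct the bundle $\cU$ of Lemma \ref{many} for each component $\Gamma_i$ and each admissible $c$. The forms defined over $\Bbbk$ are Zariski dense, so a general $A\in S_\alpha$ satisfies Lemma \ref{curve}(2) and the following conditions.
\begin{itemize}
\item[(a)] $A$ meets $\Gamma_{\rm red}$ transversally at smooth points.
\item[(b)] The generic fiber of each $\cU$ maps onto $H^0(\cO_{\Gamma_i\cap A}(d-c))$. This is Lemma \ref{onto} with $\beta=e-c$.
\item[(c)] $A(x)\ne0$ at the finitely many points of $B$ where some $\cU$ fails to lie in the image of $M_{d-c}$.
\end{itemize}

Let $\lambda\colon\cK'\to\mathcal L$ be a quotient line bundle on a cover, with $\deg\mathcal L<-1$. The bundle $\cK'$ is generically generated by $M_d$ and by the trivial bundle of pairs $(-Av,v)$ with $v\in S_e$. The map $\lambda$ kills this trivial bundle. So it is nonzero on $M_d$, where it kills $AM_e$ and, by Lemma \ref{curve}(1), also $J_d$.

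Over $L$, the form $A$ is a unit on $\xi$ and $S_e$ maps onto $\cO_\xi$. Hence $M_d/AM_e=S_d/AS_e$ over $L$. By Lemma \ref{curve}(2), the restriction of $\lambda$ to $M_d$ is induced by a nonzero functional on $H^0(\cO_{\Gamma\cap A}(d))$, which we also call $\lambda$.

Consider the components $\Gamma_i$ that meet the support of $\lambda$. Let $\Gamma_0$ be one with $\eta_i/r_i$ minimal. Multiply $\lambda$ by the $m_i$-th power of a general cone of each of the others. The result is nonzero and is supported on $\Gamma_0$. Now multiply by cones of $\Gamma_0$ for as long as the result stays nonzero. By (a), this happens at most $m_0-1$ times.

We obtain a nonzero functional $\lambda_0=G\lambda$ on $H^0(\cO_{\Gamma_0\cap A}(d-c))$, where $G$ is a product of cones and $c=\deg G$. The coefficients of $G$ lie in a line bundle $\mathcal M$ with $\deg\mathcal M\le\theta$. We have $c\le3k$, and $c\eta_0\le r_0\theta$ by the choice of $\Gamma_0$. So $c$ is admissible for $\Gamma_0$. Let $\cU$ be the corresponding bundle.

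The functional $\lambda_0$ maps $M_{d-c}$ into $\mathcal L\otimes\mathcal M$. We claim that it maps $\cU$ there too. This is clear at the points of $B$ where $\cU$ lies in the image of $M_{d-c}$. At the other points, $A$ is a unit on $\xi$ by (c), and $e-c\ge k$. So locally:
\[
S_{d-c}\otimes\cO_B=M_{d-c}+A\,S_{e-c}\otimes\cO_B .
\]
Since $\lambda_0$ kills the multiples of $A$, the claim follows.

By (b), the resulting map $\cU\to\mathcal L\otimes\mathcal M$ is nonzero. Therefore $\deg\mathcal L\ge-(2\mu+3)-\theta\ge-(2\mu+4)$.
\end{proof}

\section{The height inequality}

\subsection*{An inequality for jets}
We keep $N=2n+1$, $\kappa=2C_0n$ and $k=\kappa+1$. Let $Z$ be an effective divisor on a smooth projective curve $B$, with $\cO(Z)$ globally generated. Put $\cA=\cA_k$, and let $\cB=\bigoplus_j\cO(qjZ)\tau^{qj}\subset\cA$. A morphism $\gamma\colon\Spec\cA\to\PP^n$ is \emph{regular} if its derivative in $\tau$ at $\tau=0$ is not identically zero on $B$.

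\begin{Thm}\label{jets}
Let $d\ge Cn(\log n)^{3/2}$ and $1\le q\le k$. There are a dense open set $U_q\subset\mathbb S^n$ and a constant $M'$, independent of $B$ and $Z$, with the following property. Let $\Phi\in S_d\otimes H^0(\cB(Z))$ have its generic value in $U_q$. Let $\gamma\colon\Spec\cA\to\PP^n$ satisfy $\Phi(\gamma)=0$, and suppose that $q=1$ or that $\gamma$ is regular. Then $x=\gamma|_B$ satisfies:
\[
\deg x^*\cO(1)\le M'\deg Z .
\]
\end{Thm}

\begin{proof}
Put $\mu=\lfloor\varepsilon d/(n\log n)\rfloor$ and $e=n\mu+1$. Choose the absolute constant $\varepsilon>0$ so small that $e\le d/4$ and, by Proposition \ref{exist}, $7\mu|l|\le a/2$. If $C$ is large, then $\mu\ge1$ and $e\ge100k$. Moreover:
\[
\mu e^2\ge n^2\mu^3\ge(\varepsilon/2)^3\,\frac{d^3}{n(\log n)^3}\ge(\varepsilon/2)^3C^2\,nd\ge1000\,kd.
\]
So Proposition \ref{slope} is available. Let $U_q$ be the subset of the set $U$ of Proposition \ref{base} on which $\Phi_0$ lies in the open set of Lemma \ref{transv}.

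We may assume that $x$ is nonconstant. Normalize degrees as in \S3. We must bound $\deg Z$ from below, so we may assume that $\deg Z\le1/k$.

Write $z_0,\dots,z_n$ for the new coordinates of $\PP^N$. Consider an extension:
\[
\Phi'=\Phi+\sum_{i=0}^nz_iG_i+(\text{terms of order at least two in }z),
\]
whose new coefficients are general elements of $H^0(\cB(Z))$. This space contains $R_q$, so the conclusion of Proposition \ref{base} holds for $(\Phi',x)$ at the generic point of $B$. The $G_i$ have no common zero along $x$ at $\tau=0$. Define:
\[
\cK=\ker\Bigl(S_d\otimes\cB(Z)\ \oplus\ \cA(1)^{\oplus(n+1)}\xrightarrow{\ (\gamma^*,\,G_0,\dots,G_n)\ }\cA(d)(Z)\Bigr).
\]

We claim that $\cK\ge-(2\mu+5)$. Ampleness is an open condition. So it suffices to find one choice of the $G_i$ for which the map is surjective and $\cK\ge-(2\mu+4)$. In general coordinates, take:
\[
G_i=\sigma A\,x_0^{\mu i}x_1^{\mu(n-i)},
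\]
with $\sigma\in H^0(\cO(Z))$ and $A\in S_{d-e}$ general. The monomials give an exact sequence:
\[
0\to\cA(1-\mu)^{\oplus n}\to\cA(1)^{\oplus(n+1)}\to\cA(e)\to0.
\]
The map defining $\cK$ is surjective where $\sigma A(x)\ne0$. It is also surjective at the remaining points, since they are general and $S_d\otimes\cB\to\cA(d)$ is generically surjective.

Thus $\cK$ is an extension, by $\cA(1-\mu)^{\oplus n}\ge-\mu$, of a bundle that contains, with the same rank, the kernel of:
\[
S_d\otimes\cB\ \oplus\ \cA(e)\xrightarrow{\ (\gamma^*,\,A)\ }\cA(d).
\]
Filter this map by the powers of $\tau^q$. Its graded pieces are the maps of Proposition \ref{slope}, twisted by $\cO(qjZ)$, for truncations of $\gamma$ of lengths $k'\le q$. Modulo $\tau^q$ we have $\Phi=\Phi_0$, so these truncations are killed by $F=\Phi_0$. They are generically closed immersions, because $\gamma$ is regular or $k'=1$. The graded maps are surjective with kernels $\ge-(2\mu+4)$. This proves the claim.

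Twist $\mathcal J\times B$ by the $\mathbb G_m$-torsor of $\cO(Z)$. The result is smooth over $B$, and $(\Phi',\gamma)$ is a section of it. The normal bundle $\mathcal T$ of this section consists of the pairs $(\dot\Phi,v)$, with $v$ a section of $\gamma^*T_{\PP^N}$, such that $\dot\Phi(\gamma)+d\Phi'(v)=0$. We have $T_{\PP^N}|_{\PP^n}=T_{\PP^n}\oplus\cO(1)^{\oplus(n+1)}$. So there is an exact sequence:
\[
0\to\cK\oplus\bigl(I\otimes\cB(Z)\bigr)\to\mathcal T\to\gamma^*T_{\PP^n}\to0,
\]
where $I$ is the space of forms of degree $d$ vanishing on $\PP^n$. The bundle $I\otimes\cB(Z)$ is nef. So is the last term, which is filtered by the bundles $x^*T_{\PP^n}(iZ)$. Hence $\mathcal T\ge-(2\mu+5)$.

Some member of $\mathcal P$ vanishes along our section to an order $j\le|l|$. Its leading term is a nonzero section of:
\[
\Sym^j\mathcal T^\vee\otimes x^*\cO(-a)\otimes\cO(\chi Z),
\]
where $\chi$ is its weight under $\mathbb G_m$. Since $\mathcal P$ is finite, $|\chi|\le M_0$ for a constant $M_0\ge1$. We conclude that:
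\[
a\le(2\mu+5)|l|+M_0\deg Z\le a/2+M_0\deg Z .
\]
The theorem follows with $M'=\max(k,2M_0/a)$.
\end{proof}

\subsection*{Algebraic points}
\begin{proof}[Proof of the Main Result]
Choose $\Delta\ne0$ so that $\Delta(F_0,\dots,F_\kappa)\ne0$ implies:
\[
\sum_{qj\le\kappa}F_j\tau^{qj}\in U_q\qquad(q=1,\dots,k).
\]

Let $x\in X(\bar K)$, let $L=K(x)$, and let $q$ be the inseparable degree of $L/K$. Then $t=s^q$ for a separating element $s\in L$. The homomorphism $L\to L[[\tau]]$ with $s\mapsto s+\tau$ sends $t$ to $t+\tau^q$. So it sends $F$ to:
\[
\Phi=\sum_jD^{(j)}F\,\tau^{qj},
\]
and it sends $x$ to a solution $\gamma$ of $\Phi(\gamma)=0$. If $q>1$, then $K\subset L^p\ne L$, so $x\notin\PP^n(L^p)$ and $\gamma$ is regular. Truncate modulo $\tau^k$. If $q>k$, then $\Phi$ reduces to $F$, and we use $U_k$.

Let $R$ be the different of $s\colon B\to\PP^1$. Then $\deg R=2g(B)-2+2\deg s$, and $\deg s\le[L:K]\deg t$. We check that the coefficient of $\tau^i$ in the image of a regular function has poles bounded by $2iR$.

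The substitution $s\mapsto s+\tau$ is regular on all of $\PP^1$. Let $v=\phi(u)$ express a local parameter of $\PP^1$ in terms of one of $B$. The image $u+\epsilon$ of $u$ solves $\phi(u+\epsilon)=\phi(u)+\tau f$, where $f$ has regular coefficients. Put $\tau=\phi'(u)^2\tau_1$ and $\epsilon=\phi'(u)\epsilon_1$. The equation becomes $\epsilon_1+O(\epsilon_1^2)=\tau_1f$, with regular coefficients, so its solution has regular coefficients too. This gives the bound on the poles.

Let $Z_0$ be an effective divisor on $B_0$ that bounds the poles of $F,\dots,D^{(\kappa)}F$. Let $Z$ be the sum of $2R$, of the pullback of $Z_0$, and of an effective divisor of degree $2g(B)$. Then $\cO(Z)$ is globally generated, and $(\Phi,\gamma)$ satisfies the hypotheses of Theorem \ref{jets}. Hence:
\[
\deg x^*\cO(1)\le M'\Bigl(6g(B)+[L:K](4\deg t+\deg Z_0)\Bigr).
\]
It remains to divide by $[L:K]$.
\end{proof}

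\begin{proof}[Proof of the Corollary]
Let $\mathbb F_Q$ be the field of constants of $K$, and let $g_0$ be its genus. Apply the Main Result to $K\bar{\mathbb F}_p$. Suppose that $F$ satisfies its hypothesis. For $x\in X(L)$, the quantity $g(x)$ is at most the genus of $L$. So $X(L)$ has bounded height, and it is finite by Northcott's theorem.

For $\deg E$ large, there is a place $v$ of $K$ of degree $f=\lfloor(\deg E-2g_0)/k\rfloor$ that lies outside $E$ and at which $t$ is finite and unramified. By Riemann--Roch, the value at $v$ of $(F,D^{(1)}F,\dots,D^{(\kappa)}F)$ is uniformly distributed among the $\mathbb F_{Q^f}$-points of $S_d^{\kappa+1}$. By the Schwartz--Zippel bound, $\Delta$ vanishes there with probability at most $Q^{-f}\deg\Delta$.
\end{proof}

\end{document}
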